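\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\En}{\mathrm{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Ric}{\operatorname{Ricci}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemmaA}{Lemma}
\renewcommand{\thelemmaA}{A.\arabic{lemmaA}}
\newtheorem{lemmaB}{Lemma}
\renewcommand{\thelemmaB}{B.\arabic{lemmaB}}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[A dimension-free comparison of spectra]{A dimension-free comparison of spectra and its application to harmonic functions}
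\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the spectrum of a closed $n$-manifold satisfying $\Ric\geq n-1$ with that of the unit sphere. For each fixed $l$, the number of eigenvalues not exceeding $l(l+n-1)$ is at most $1+o(1)$ times the spherical number as $n\to\infty$. Moreover $\lambda_{Ck}\geq(1-\delta)\lambda_k(\sphere^n)$ for all $k$, with $C$ depending on $\delta$ alone. The same method shows that Yau's inequality for the dimension of harmonic functions of polynomial growth, which is false as stated, holds with a factor $1+o(1)$ in each fixed integer degree as $n\to\infty$, and with a factor independent of $n$ in each real degree.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies how far the spectrum of a manifold with a positive lower Ricci bound can fall below that of the round sphere. We look for estimates which do not deteriorate as the dimension grows (see Theorem \ref{MT1}).

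Eigenvalues are numbered from $\lambda_0=0$ and repeated according to multiplicity, and $\NN_M(\lambda)=\#\{k:\lambda_k(M)\leq\lambda\}$. The distinct eigenvalues of the unit sphere $\sphere^n$ are $\Lambda_l=l(l+n-1)$.

The classical estimates of Cheng, Li--Yau, Gromov and Gallot determine $\lambda_k$ only up to large factors depending on the dimension. F.~Cerocchi \cite{Ce} reviews them and obtains a comparison with ratio close to $1$ for two manifolds which are Gromov--Hausdorff close, by pulling back eigenfunctions along a map. When only the curvature is controlled, the basic question is the one recorded by T.~Colding and W.~Minicozzi \cite[p.~261]{CM2}, and conjectured for metrics on spheres by E.~Milman \cite{Mi}: does $\Ric_g\geq(n-1)g$ imply
\begin{equation}\label{CMq}
\lambda_k(M^n,g)\geq\lambda_k(\sphere^n)\qquad\text{for every }k\,?
\end{equation}
For $k\leq n+1$ this is Lichnerowicz's theorem. P.~B\'erard and S.~Gallot \cite{BG} proved the averaged inequality
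\begin{equation}\label{BGineq}
\sum_k e^{-t\lambda_k(M,g)}\leq\sum_k e^{-t\lambda_k(\sphere^n)}\qquad(t>0),
\end{equation}
and Milman \cite{Mi} proved (\ref{CMq}) up to a universal factor for $k\geq4^n$. We now know that (\ref{CMq}) is true for $n=2$ and false for every $n\geq3$ (S.~Lin, H.~Wang and G.~Xu \cite{LWX}, S.~Aryan \cite{Ar}). The weaker inequality $\NN_M(\Lambda_l)\leq\NN_{\sphere^n}(\Lambda_l)$ is posed as a question in \cite{LWX}.

There is a parallel problem on complete manifolds with $\Ric_g\geq0$. Let $h_d(M)$ be the dimension of the space of harmonic functions of growth order at most $d$. S.~T.~Yau \cite[Problem 48]{Ya} asked whether $h_d(M)$ is finite and whether
\begin{equation}\label{Yq}
h_d(M^n)\leq h_d(\R^n).
\end{equation}
P.~Li and L.~F.~Tam \cite{LT} proved (\ref{Yq}) for $d=1$. Colding and Minicozzi proved finiteness \cite{CM1} and the bound $C(n)d^{n-1}$ for $d\geq1$ \cite{CM2} (see also \cite{Li}). For fixed $d>1$ this bound is exponential in $n$, whereas $h_d(\R^n)$ has order $n^{\lfloor d\rfloor}$. Inequality (\ref{Yq}) fails for some non-integer $d$ (H.~Donnelly \cite{Do}), and counterexamples with integer $d$ have recently been constructed \cite{O1,O2}.

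We prove that both comparisons survive in a form which is uniform in the dimension, and that they are asymptotically exact at the integer levels. Throughout, $n\geq2$ and $C_l$ denotes a constant depending only on $l$, whose value may change from line to line.

\begin{thm}\label{MT1}
Let $(M,g)$ be a closed, connected Riemannian manifold of dimension $n$ with $\Ric_g\geq(n-1)g$.
\begin{itemize}
\item[(i)] For every integer $l\geq1$,
$$\NN_M(\Lambda_l)\leq\big(1+C_l\,n^{-\frac1{20l}}\big)\,\NN_{\sphere^n}(\Lambda_l).$$
\item[(ii)] For every $\delta\in(0,1)$ there is a positive integer $C(\delta)$, depending only on $\delta$, such that
$$\lambda_{C(\delta)k}(M,g)\geq(1-\delta)\,\lambda_k(\sphere^n)\qquad\text{for every }k.$$
\end{itemize}
\end{thm}

For $l\geq0$ and $\delta\in(0,1]$ we write
$$\Theta_l(\delta)=\frac1\delta\Big(\log\frac2\delta\Big)^{l+1}.$$

\begin{thm}\label{MT2}
Let $(M,g)$ be a complete, connected Riemannian manifold of dimension $n$ with $\Ric_g\geq0$.
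\begin{itemize}
\item[(i)] For every integer $d\geq1$,
$$h_d(M)\leq\big(1+C_d\,n^{-\frac1{20d}}\big)\,h_d(\R^n).$$
\item[(ii)] For every real $d\geq0$, with $l=\lfloor d\rfloor$,
$$h_d(M)\leq C_l\,\Theta_l(l+1-d)\,h_d(\R^n).$$
\end{itemize}
The same upper bounds hold for the dimension of the space of ancient solutions of the heat equation of growth order at most $d$.
\end{thm}

The method also applies to drift Laplacians, for instance to those of gradient shrinking Ricci solitons.

\begin{thm}\label{MT3}
Let $(M,g)$ be complete and connected, of dimension $n$, and let $V$ be a smooth function with $\Ric_g+\Hess V\geq Kg$, where $K>0$. Let $\NN$ be the counting function of $-\Delta+\nabla V\cdot\nabla$ on $L^2(e^{-V}dv_g)$. Then, for integers $l$ and for $\delta\in(0,1]$,
\begin{align}
\NN\big((l+1-\delta)K\big)&\leq C_l\,\Theta_l(\delta)\,n^l&&(l\geq0),\label{quant}\\
\NN(lK)&\leq\big(1+C_l\,n^{-\frac1{20l}}\big)\frac{n^l}{l!}&&(l\geq1).\label{sharp}
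\end{align}
\end{thm}

\begin{rmk}
\begin{enumerate}
\item The leading constants in Theorem \ref{MT1} (i), Theorem \ref{MT2} (i) and (\ref{sharp}) are attained by the sphere, the Euclidean space and the Gaussian space. In Theorem \ref{MT1} (ii) neither the loss $\delta$ nor the factor $C(\delta)$ can be removed (Example \ref{ex1}). Inequality (\ref{quant}) is optimal in $n$, and optimal in $\delta$ up to the logarithm (Example \ref{ex2}).
\item For fixed $\lambda$ and large $n$, the heat trace inequality (\ref{BGineq}) bounds $\NN_M(\lambda n)$ by about $(en/\lambda)^\lambda$. This loses a power of $n$ when $\lambda$ is not an integer, and a factor about $\sqrt{2\pi\lambda}$ when it is. Our results remove both losses. For example, the number of eigenvalues below $(2-\delta)n$ is at most linear in $n$.
\item Nothing is assumed on the topology, the volume or the sectional curvature of $M$, and no map between $M$ and the model is constructed.
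\item We do not decide whether $\NN_M(\Lambda_l)\leq\NN_{\sphere^n}(\Lambda_l)$ holds exactly, nor whether $h_d(M)/h_d(\R^n)$ is bounded uniformly in both $n$ and the integer $d$.
\end{enumerate}
\end{rmk}

The three theorems follow from a single statement on orthonormal families. The heat measures $\nu$ and the mean energy $\En(U)$ are introduced in Definition \ref{def}. When $U$ consists of eigenfunctions in Theorem \ref{MT3}, $\En(U)$ is their mean eigenvalue divided by $K$.

\begin{prop}\label{tech}
Let $(M,g)$ be complete and connected, of dimension at most $n$, with $\Ric_g+\Hess V\geq Kg$ and $K\geq0$. Let $\nu$ be a heat measure and let $U=(u_1,\dots,u_N)$ be smooth functions, orthonormal in $L^2(\nu)$.
\begin{itemize}
\item[(i)] If $\En(U)<l+1-\delta$, with $l\geq0$ an integer and $\delta\in(0,1]$, then $N\leq C_l\,\Theta_l(\delta)\,n^l$.
\item[(ii)] If $\En(U)<l+n^{-1/2}$, with $l\geq1$ an integer, then $N\leq\big(1+C_l\,n^{-\frac1{20l}}\big)\,n^l/l!$.
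\end{itemize}
\end{prop}

\begin{rmk}[The method]
We apply the heat flow to the matrix $UU^t$. On average this deforms a rank one matrix, whose nonzero eigenvalue has mean $N$, into the identity. Informally, the trace is carried from large eigenvalues to small ones by jumps. The mean number of jumps is at most $\En(U)$, and one jump divides an eigenvalue by at most about $n$. The integer exponent in (\ref{quant}) reflects the fact that a short jump costs as much as a long one. The proof replaces this picture by two inequalities (Lemma \ref{fisher}) and two explicit convex functions.

The quantities in Lemma \ref{fisher} are the symmetric and the right logarithmic derivative Fisher informations of quantum statistics (see \cite{Pe}). Matrix-valued Bakry--\'Emery arguments were developed in \cite{GJL,BGJ,HT} for logarithmic Sobolev and concentration inequalities. Following a trace function of a random matrix process is familiar from stochastic localization \cite{El}.
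\end{rmk}

\section{Analytic and probabilistic tools}

In this section and the next, $(M,g,V)$, $K$ and $n$ are as in Proposition \ref{tech}. Let $L=\Delta-\nabla V\cdot\nabla$ and $P_s=e^{sL}$. The diffusion $X$ generated by $L$ does not explode. If $K>0$, the measure $e^{-V}dv_g$ is finite and we denote its normalization by $\mu$. In that case $L$ has discrete spectrum and $P_sf\to\int f\,d\mu$ pointwise as $s\to\infty$, for $f\in C_c^\infty(M)$ (see \cite{BGL,Mi}). Put
$$\tau(s)=\int_0^se^{-2Kr}\,dr,\qquad\sigma_s^2=\frac{e^{-2Ks}}{2\tau(s)}.$$

\begin{defn}\label{def}
For $o\in M$ and $0<T<\infty$, the \emph{heat measure} $\nu=\nu_T$ is defined by $\int f\,d\nu=P_Tf(o)$. If $K>0$ we also allow $T=\infty$, with $\nu_\infty=\mu$. The \emph{mean energy} of an orthonormal family $U=(u_1,\dots,u_N)$ in $L^2(\nu)$ is
$$\En(U)=\frac{2\tau(T)}N\sum_{a=1}^N\int_M|\nabla u_a|^2\,d\nu.$$
\end{defn}

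The curvature assumption is used through the following known facts.

\begin{prop}[\cite{Bi,EL}, {\cite[Chapter 2]{Wa}}, {\cite[Theorem 5.5.2]{BGL}}]\label{tools}
Let $s>0$ and let $X$ start at $x$. There are a random linear map $W:T_xM\to T_{X_s}M$ and a random vector $\xi\in T_xM$ such that, for $f\in C_c^\infty(M)$ and $v\in T_xM$:
\begin{itemize}
\item[(i)] $d_xP_sf(v)=\EE[df(Wv)]$, and $\|W\|\leq e^{-Ks}$;
\item[(ii)] $d_xP_sf(v)=\EE[f(X_s)\langle\xi,v\rangle]$, and $\EE\,e^{\langle\xi,v\rangle}\leq e^{\sigma_s^2|v|^2/2}$.
\end{itemize}
Moreover, with $\Ent(Z)=\EE[Z\log Z]-\EE Z\,\log\EE Z$,
\begin{itemize}
\item[(iii)] $\Ent\big(f(X_s)^2\big)\leq4\tau(s)\,P_s(|\nabla f|^2)(x)$.
\end{itemize}
\end{prop}

\begin{rmk}
Here $W=W_s$ is the damped parallel transport, and (ii) is Bismut's formula. More precisely, $\langle\xi,v\rangle$ is the It\^o integral over $[0,s]$ of $2^{-1/2}\ell(r)W_rv$ against the driving Brownian motion, where $\ell(r)=e^{2Kr}/(e^{2Ks}\tau(s))$ has integral $1$. Since $\|W_r\|\leq e^{-Kr}$, its quadratic variation is at most $\sigma_s^2|v|^2$, which gives the exponential bound.
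\end{rmk}

\begin{lemma}\label{score}
With the same notation, for $0<\varepsilon\leq\frac12$,
$$\EE\big[f(X_s)^2|\xi|^2\big]\leq(1+\varepsilon)\,n\,\sigma_s^2\,P_s(f^2)(x)+\frac4\varepsilon\,e^{-2Ks}P_s(|\nabla f|^2)(x).$$
\end{lemma}

\textbf{Proof.} Let $Z=\varepsilon|\xi|^2/(2\sigma_s^2)$ and let $G$ be an independent standard Gaussian vector in $T_xM$. By Proposition \ref{tools} (ii),
$$\EE\,e^Z=\EE\,e^{\sqrt\varepsilon\langle\xi,G\rangle/\sigma_s}\leq\EE\,e^{\varepsilon|G|^2/2}\leq(1-\varepsilon)^{-n/2}\leq e^{n\varepsilon(1+\varepsilon)/2}.$$
The entropy inequality $\EE[f^2Z]\leq\Ent(f^2)+\EE[f^2]\log\EE\,e^Z$ and Proposition \ref{tools} (iii) give
$$\EE[f^2Z]\leq4\tau(s)P_s(|\nabla f|^2)+\tfrac12n\varepsilon(1+\varepsilon)P_s(f^2).$$
Multiply by $2\sigma_s^2/\varepsilon$. $\Box$

\section{Counting orthonormal functions in the presence of a bound on the mean energy}

It suffices to prove Proposition \ref{tech} when $U$ has compact support and $T<\infty$. Indeed, $M$ is complete, so multiplying $U$ by suitable cut-off functions changes its Gram matrix and its energy arbitrarily little. For compactly supported $U$, the same is true when $\nu_\infty$ is replaced by $\nu_T$ with $T$ large. After orthonormalizing again, the strict bound on $\En(U)$ persists. We make both assumptions from now on.

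\subsection{Two Fisher information inequalities}

Fix $\kappa>0$, regard $U$ as a column vector, and consider the symmetric $N\times N$ matrices
$$\rho_s=P_s(UU^t)+\kappa\Id,\qquad A_s=\big(P_s\langle\nabla u_a,\nabla u_b\rangle\big)_{a,b}.$$
For given $s>0$ and $x\in M$, choose an orthonormal basis $\{e_i\}$ of $T_xM$ and write $\partial_i$ for the derivative along $e_i$. Choose also an orthonormal basis of $\R^N$ in which $\rho_s(x)$ is diagonal, with eigenvalues $\alpha_a\geq\kappa$. In this basis put
$$w_{ab}=\sum_i\big((\partial_i\rho_s)_{ab}\big)^2.$$

\begin{lemma}\label{fisher}
At the point $x$ we have, for $0<\varepsilon\leq\frac12$:
\begin{itemize}
\item[(i)] $\displaystyle\sum_{a,b}\frac{w_{ab}}{\alpha_a+\alpha_b}\leq2e^{-2Ks}\tr A_s$;
\item[(ii)] $\displaystyle\sum_b\frac{w_{ab}}{\alpha_b}\leq(1+\varepsilon)\,n\,\sigma_s^2\,\alpha_a+\frac4\varepsilon\,e^{-2Ks}(A_s)_{aa}$ for every $a$.
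\end{itemize}
\end{lemma}

\textbf{Proof.} After a constant rotation of $U$, the chosen basis of $\R^N$ is the canonical one.

(i) Let $I$ be the left hand side. Let $S_i$ be the constant symmetric matrix with entries $(\partial_i\rho_s(x))_{ab}/(\alpha_a+\alpha_b)$. Then
$$I=\sum_i\tr(S_i\,\partial_i\rho_s),\qquad\EE\sum_i|S_iU(X_s)|^2\leq\sum_i\tr(S_i\rho_sS_i)=\frac I2.$$
Apply Proposition \ref{tools} (i) to the functions $U^tS_iU$, and then the Cauchy--Schwarz inequality:
$$I=2\,\EE\sum_i\langle S_iU(X_s),dU(We_i)\rangle\leq2\Big(\frac I2\Big)^{1/2}\big(e^{-2Ks}\tr A_s\big)^{1/2}.$$

(ii) By Proposition \ref{tools} (ii), $(\partial_i\rho_s)_{ab}=\EE[u_a(X_s)\,u_b(X_s)\,\xi_i]$, where $\xi_i=\langle\xi,e_i\rangle$. The random variables $u_b(X_s)$ are orthogonal, with second moments at most $\alpha_b$. Bessel's inequality gives
$$\sum_b\frac{((\partial_i\rho_s)_{ab})^2}{\alpha_b}\leq\EE[u_a(X_s)^2\,\xi_i^2].$$
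Sum over $i$ and apply Lemma \ref{score}. $\Box$

\subsection{A general counting lemma}

For $\alpha>\beta>0$ we write
$$B(\alpha,\beta)=\frac{\alpha-\beta}{\alpha+\beta}.$$
We call a continuous function $\varphi_t(\alpha)$ on $[0,1]\times[0,\infty)$ a \emph{potential} if it is convex in $\alpha$, vanishes for $\alpha=0$, and is $C^1$ on $J\times(0,\infty)$ for each closed interval $J$ of some finite subdivision of $[0,1]$. We put $\psi_t=\partial_\alpha\varphi_t$.

\begin{lemma}\label{general}
Let $\varphi$ be a potential and $0<\varepsilon\leq\frac12$. Let $\Gamma,\eta\geq0$ be integrable on $[0,1]$, and let $\zeta_t(\alpha)\geq0$ be bounded and measurable. Assume that, for all but finitely many $t$ and all $\alpha>\beta>0$,
\begin{itemize}
\item[(a)] $\displaystyle\psi_t(\alpha)-\psi_t(\beta)\leq\Gamma(t)\,B(\alpha,\beta)+\zeta_t(\alpha)\,\frac{\alpha-\beta}\beta$;
\item[(b)] $\displaystyle(1+\varepsilon)\,\frac nt\,\alpha\,\zeta_t(\alpha)\leq\partial_t\varphi_t(\alpha)+\eta(t)\,\alpha$.
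\end{itemize}
Then
$$\frac{\varphi_0(N)}N-\varphi_1(1)\leq\En(U)\int_0^1\Big(\Gamma(t)+\frac4\varepsilon\|\zeta_t\|_\infty\Big)dt+\int_0^1\eta(t)\,dt.$$
\end{lemma}

\textbf{Proof.} Let $\chi$ be a smooth probability density supported near $0\in\R$. Replace $\varphi_t(\alpha)$ and $\zeta_t(\alpha)$ by
$$\int e^{-y}\varphi_t(e^y\alpha)\chi(y)\,dy\qquad\text{and}\qquad\int\zeta_t(e^y\alpha)\chi(y)\,dy.$$
This preserves (a) and (b) and does not increase $\|\zeta_t\|_\infty$. Since $\chi$ may be concentrated at $0$ afterwards, we can assume that $\varphi_t$ and $\zeta_t$ are smooth in $\alpha>0$.

Let $X$ start at $o$, put $t=t(s)=\tau(s)/\tau(T)$, and define
$$F(s)=\EE\,\tr\varphi_{t(s)}\big(\rho_s(X_{T-s})\big),\qquad0\leq s\leq T.$$
The process $r\mapsto\rho_{T-r}(X_r)$ is a martingale. Its eigenvalues stay in a compact subset of $(0,\infty)$, and $\nabla\rho_s$ is bounded by Proposition \ref{tools} (i). We use It\^o's formula and the formula for the second derivative of a trace function (see \cite[Chapter V]{Bh}). They show that $F$ is absolutely continuous and that
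$$F'(s)=t'(s)\,\EE\,\tr(\partial_t\varphi_t)(\rho_s)-\EE\,D,\qquad D=\sum_{a,b}w_{ab}\,\frac{\psi_t(\alpha_a)-\psi_t(\alpha_b)}{\alpha_a-\alpha_b}.$$
Everything is evaluated at $X_{T-s}$, and the quotient means $\psi_t'(\alpha_a)$ when $\alpha_a=\alpha_b$. By (a), each quotient is at most
$$\frac{\Gamma(t)}{\alpha_a+\alpha_b}+\frac{\zeta_t(\alpha_a)}{\alpha_b}+\frac{\zeta_t(\alpha_b)}{\alpha_a}.$$
Lemma \ref{fisher} then gives
$$D\leq2e^{-2Ks}\Big(\Gamma(t)+\frac4\varepsilon\|\zeta_t\|_\infty\Big)\tr A_s+2(1+\varepsilon)\,n\,\sigma_s^2\sum_a\alpha_a\,\zeta_t(\alpha_a).$$
By the semigroup property and the definitions,
$$2e^{-2Ks}\,\EE\tr A_s=t'(s)\,N\,\En(U),\qquad\EE\tr\rho_s=(1+\kappa)N,\qquad2\sigma_s^2=\frac{t'(s)}{t(s)}.$$
Hence (b) yields
$$F'(s)\geq-N\,t'(s)\Big[\En(U)\Big(\Gamma(t)+\frac4\varepsilon\|\zeta_t\|_\infty\Big)+(1+\kappa)\,\eta(t)\Big].$$
We integrate over $[0,T]$ and let $\kappa\to0$. Since $\rho_T(o)=(1+\kappa)\Id$, we have $F(T)\to N\varphi_1(1)$. Since $UU^t$ has rank at most one and trace $|U|^2$, we have $F(0)\to\int\varphi_0(|U|^2)\,d\nu$. By Jensen's inequality this last integral is at least $\varphi_0(N)$. $\Box$

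\subsection{Proof of Proposition \ref{tech} (i)}

Our potentials are built from the functions
\begin{equation}\label{steps}
\theta(x)=\max\Big\{0,\frac{x-1}{x+1}\Big\},\qquad\Phi_c(\alpha)=\int_0^\alpha\theta\Big(\frac yc\Big)dy,\qquad\omega(x)=\frac{1+2\log x}x,
\end{equation}
whose elementary properties are proved in Appendix A.

Assume first that $n\geq27(l+1)/\delta$. Put
$$t_0=\frac\delta{3(l+1)^2},\qquad q=q(t)=6n\Big(1+\log\frac1{\max\{t,t_0\}}\Big),\qquad\varphi_t=\sum_{j=0}^l\Phi_{q^j}.$$
We apply Lemma \ref{general} with $\varepsilon=\frac12$ and $\eta=0$.

For $t<t_0$ we take $\Gamma=l+1$ and $\zeta_t=0$. Then (a) follows from Lemma \ref{A1} (i), and (b) holds because $\partial_t\varphi_t=0$.

For $t>t_0$, Lemma \ref{A2} gives (a) with
$$\Gamma=1+\frac1n,\qquad\zeta_t(\alpha)=\frac4\alpha\sum_{j=1}^lq^{j-1}\,\theta\Big(\frac\alpha{q^j}\Big)\leq\frac6q\leq\frac1n.$$
Since $q'(t)=-6n/t$, Lemma \ref{A1} (iii) gives
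$$\partial_t\varphi_t(\alpha)\geq\frac{6n}t\sum_{j=1}^lj\,q^{j-1}\,\theta\Big(\frac\alpha{q^j}\Big)\geq\frac32\cdot\frac nt\,\alpha\,\zeta_t(\alpha),$$
which is (b).

We have $\varphi_1(1)=0$. Lemma \ref{general} and the assumption $\En(U)<l+1-\delta$ therefore give
$$\frac{\varphi_0(N)}N\leq\En(U)\Big(1+(l+1)t_0+\frac9n\Big)<l+1-\frac\delta3.$$
Let $Q=q(0)\geq6$ and $x=N/Q^l$. If $x\geq1$, Lemma \ref{A1} (ii) gives
$$\frac{\varphi_0(N)}N\geq l+1-\sum_{i=0}^l\omega(xQ^i)\geq l+1-\omega(x)\Big(1+2\sum_{i\geq1}6^{-i/2}\Big)\geq l+1-3\omega(x).$$
Thus $\omega(x)>\delta/9$. As $\omega(x)\leq2/\sqrt x$, this implies first $x<(18/\delta)^2$, and then $x<\frac9\delta(1+4\log\frac{18}\delta)$. The last bound is also true if $x<1$. Consequently
$$N\leq\frac9\delta\Big(1+4\log\frac{18}\delta\Big)\Big(6n\Big(1+\log\frac{3(l+1)^2}\delta\Big)\Big)^l\leq C_l\,\Theta_l(\delta)\,n^l.$$

Assume now that $n<27(l+1)/\delta$. Recall that $n$ is only an upper bound for the dimension. We may thus apply the case just proved with $(l,\delta,n)$ replaced by $(l+1,\,1,\,27(l+2)n)$. We obtain $N\leq C_l\,n^{l+1}\leq27(l+1)\,C_l\,n^l/\delta$. $\Box$

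\subsection{Proof of Proposition \ref{tech} (ii)}

Part (i), applied at level $l+1$, bounds $N$ in terms of $l$ and $n$. We may therefore assume that $n$ is large in terms of $l$. We may also assume that $N\geq n^l/l!$. In this subsection the constants in $O(\cdot)$ depend only on $l$. Put
$$z=n^{\frac1{16l}},\qquad h=z^{-4},\qquad q=nz^4,\qquad\varepsilon=n^{-1/2},\qquad H=1+z^2\log\frac1h,$$
and, for $1\leq j\leq l$,
$$c_j=q^{j-1},\qquad H_j(t)=H+\log j-\log(1+h-t).$$
Note that
\begin{equation}\label{Hbounds}
z^2\log\frac1h\leq H_j(t)\leq H_*:=H+\log\frac lh=O(z^2\log z).
\end{equation}
The potential is the entropy, corrected by $l$ high steps:
$$\varphi_t(\alpha)=\alpha\log\alpha-\alpha+\sum_{j=1}^lH_j(t)\,\Phi_{c_j}(\alpha),\qquad\psi_t(\alpha)=\log\alpha+\sum_{j=1}^lH_j(t)\,\theta\Big(\frac\alpha{c_j}\Big).$$
For $0\leq j\leq l$ put
$$\gamma_j(t)=\frac{t\,(j+h)}{n\,(1+h-t)}\leq\gamma_*:=\frac{l+1}{nh}=O(n^{-3/4}),\qquad\Gamma_0(t)=H-1+\log\frac nt.$$
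Finally let $j(\alpha)=\#\{i:\alpha\geq z^2c_i\}$ and $k(\alpha)=\#\{i:\alpha>c_i\}$. As $1<z^2<q$, we have $j(\alpha)\in\{k(\alpha)-1,k(\alpha)\}$.

Let $\alpha>\beta>0$ and $0<t\leq1$. Write $R=\alpha/\beta$, $B=B(\alpha,\beta)$, $j=j(\alpha)$, $k=k(\alpha)$, and
$$J_i=\theta(\alpha/c_i)-\theta(\beta/c_i).$$
Then $J_i=0$ for $i>k$. We agree that $H_kJ_k=0$ if $k=0$.

\begin{lemma}\label{topstep}
For $n$ large in terms of $l$,
$$\log R+H_kJ_k\leq(1+3\varepsilon)(\Gamma_0+\gamma_*)\,B+\gamma_j\,(R-1).$$
\end{lemma}

\textbf{Proof.} Suppose that $R\leq\sqrt n$. We have
$$\frac{\log R}B=\log R+\frac{2\log R}{R-1}\leq\frac12\log n+2,$$
and $H_kJ_k\leq H_*B$ by Lemma \ref{A1} (i). Since $\log\frac1h\leq\frac14\log n$, the left hand side is at most $(H+\frac34\log n+\log l+2)B$. For large $n$ this is at most $\Gamma_0B$.

Suppose that $R>\sqrt n$, so that $1\leq(1+3\varepsilon)B$. Put
$$\widetilde H=H+\log(j+h)-\log(1+h-t).$$
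The inequality $\log y\leq y-1$, applied to $y=\gamma_jR$, gives
$$\log R\leq\Gamma_0-\widetilde H+\gamma_j+\gamma_j(R-1).$$
It remains to check that $H_kJ_k\leq\widetilde H$. There are three cases.
\begin{itemize}
\item If $k=0$, then $j=0$ and $\widetilde H\geq(z^2-1)\log\frac1h\geq0$.
\item If $j=k\geq1$, then $H_kJ_k\leq H_k\leq\widetilde H$.
\item If $j=k-1$, then $\alpha<z^2c_k$, so $J_k\leq\theta(z^2)\leq1-z^{-2}$. By (\ref{Hbounds}), $H_kJ_k\leq H_k+\log h$. This is at most $\widetilde H$, because $kh\leq k-1+h$. $\Box$
\end{itemize}

\medskip
\textbf{End of the proof of Proposition \ref{tech}.} By Lemma \ref{A1} (i), the remaining steps satisfy
$$\sum_{i<k}H_iJ_i\leq H_*\min\Big\{lB,\ \frac4q(R-1)\Big\}.$$
We use the first bound for $t<h$ and the second for $t\geq h$. Together with Lemma \ref{topstep}, this proves hypothesis (a) of Lemma \ref{general} with
$$\Gamma(t)=(1+3\varepsilon)(\Gamma_0(t)+\gamma_*)+lH_*\mathbf 1_{t<h},\qquad\zeta_t(\alpha)=\gamma_{j(\alpha)}(t)+\frac{4H_*}q\mathbf 1_{t\geq h}.$$
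By Lemma \ref{A1} (ii),
$$\partial_t\varphi_t(\alpha)=\frac1{1+h-t}\sum_{i=1}^l\Phi_{c_i}(\alpha)\geq\frac{j(\alpha)\,(1-2/z)}{1+h-t}\,\alpha.$$
Hence hypothesis (b) holds with
$$\eta(t)=\frac{l\varepsilon+2l/z+2h}{1+h-t}+\frac{8H_*}{z^4\,t}\mathbf 1_{t\geq h}.$$
Since $\int_0^1\Gamma_0=H+\log n$ and $\varepsilon\leq z^{-8}$, we find
$$\int_0^1\Gamma=H+\log n+O(z^{-1}),\qquad\frac{\|\zeta_t\|_\infty}\varepsilon=O(n^{-1/4}),\qquad\int_0^1\eta=O\Big(\frac{\log z}z\Big).$$

Next we evaluate the potential at the two ends. We have $\varphi_1(1)=-1$. For every $j$ we have $N/c_j\geq n^{3/4}/l!$, so Lemma \ref{A1} (ii) gives $\Phi_{c_j}(N)/N\geq1-O(n^{-3/8})$. Also $H_j(0)\geq H+\log j-h$. Therefore
$$\frac{\varphi_0(N)}N-\varphi_1(1)\geq\log N+lH+\log l!-O(z^{-1}).$$
As $\En(U)<l+\varepsilon$, Lemma \ref{general} gives
$$\log N+lH+\log l!\leq l\,(H+\log n)+O\Big(\frac{\log z}z\Big).$$
The terms $lH$ cancel, and $(\log z)/z=O(n^{-\frac1{20l}})$. $\Box$

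\section{Comparison with the model spaces in terms of a lower Ricci bound}

Let $m_i$ denote the multiplicity of $\Lambda_i$ on $\sphere^n$. The sequence $m_i$ is increasing, and
\begin{equation}\label{mult}
m_i\geq\binom{n+i-1}i\geq\frac{n^i}{i!},\qquad h_i(\R^n)\geq\binom{n+i-1}i\geq\frac{n^i}{i!}.
\end{equation}

\subsection{Proof of Theorems \ref{MT3} and \ref{MT1}}

Let $U$ be an orthonormal basis, in $L^2(\mu)$, of the sum of the eigenspaces with eigenvalue at most $\lambda$. Since $2\tau(\infty)=1/K$, we have $\En(U)\leq\lambda/K$. Proposition \ref{tech} (i), applied with $\delta/2$, gives (\ref{quant}). Proposition \ref{tech} (ii) gives (\ref{sharp}). This proves Theorem \ref{MT3}.

For Theorem \ref{MT1} we take $V=0$ and $K=n-1$. If $n$ is large in terms of $l$, then
$$\frac{\Lambda_l}{n-1}=l+\frac{l^2}{n-1}<l+n^{-1/2},$$
and (i) follows from Proposition \ref{tech} (ii) and (\ref{mult}). For the finitely many other values of $n$, inequality (\ref{quant}) at a higher level bounds $\NN_M(\Lambda_l)$ in terms of $l$, and we enlarge $C_l$.

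\medskip
\textbf{End of the proof of Theorem \ref{MT1}.} We claim that, for all $l\geq0$,
\begin{equation}\label{claim}
\NN_M\big((1-\delta)\Lambda_{l+1}\big)\leq C(\delta)\,\NN_{\sphere^n}(\Lambda_l).
\end{equation}
This implies (ii). Indeed, if $\lambda_k(\sphere^n)=\Lambda_{l+1}$, then $\NN_{\sphere^n}(\Lambda_l)\leq k$. So at most $C(\delta)k$ eigenvalues of $M$ lie in $[0,(1-\delta)\lambda_k(\sphere^n)]$, and the next one lies above this interval.

Suppose that $l+1<4/\delta$. If $n-1\geq8/\delta^2$, then
$$\frac{(1-\delta)\Lambda_{l+1}}{n-1}=(1-\delta)(l+1)\Big(1+\frac{l+1}{n-1}\Big)\leq l+1-\frac\delta2,$$
and (\ref{claim}) follows from (\ref{quant}) and (\ref{mult}). If $n-1<8/\delta^2$, both $n$ and $l$ are bounded in terms of $\delta$. By (\ref{quant}), so is the left hand side of (\ref{claim}).

Suppose that $l+1\geq4/\delta$, and let $j=\lceil(1-\frac\delta2)(l+1)\rceil$. Then
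$$\Lambda_j\geq\Big(\frac j{l+1}\Big)^2\Lambda_{l+1}\geq(1-\delta)\Lambda_{l+1},\qquad l+1-j\geq\frac\delta4(l+1)\geq1.$$
By (\ref{BGineq}) and Lemma \ref{B1},
$$\NN_M(\Lambda_j)\leq8(j+1)\,m_j\leq\frac{32}\delta\,(l+1-j)\,m_j\leq\frac{32}\delta\,\NN_{\sphere^n}(\Lambda_l).\quad\Box$$

\subsection{Proof of Theorem \ref{MT2}}

Here $V=0$ and $K=0$. We select a good scale from the growth of a Gram determinant, an idea which goes back to \cite{CM1,Li} (see \cite{CM3} for Gaussian weights).

Let $U=(u_1,\dots,u_N)$ be linearly independent solutions of the heat equation on $M\times(-\infty,0]$ with
$$|U(x,-T)|\leq C\big(1+\operatorname{dist}(o,x)+\sqrt T\big)^d.$$
Harmonic functions of growth order at most $d$ are a particular case. If $X$ starts at $o$, then $Z_T=U(X_T,-T)$ is a local martingale. By the Laplacian comparison theorem, $\operatorname{dist}(o,X_r)$ is dominated by an $n$-dimensional Bessel process (see \cite[Chapter 3]{Hs}). Hence $Z$ is a square integrable martingale, and the matrix $G(T)=\EE[Z_TZ_T^t]$ satisfies $G(T)\leq C'(1+T)^d\Id$. It\^o's isometry shows that $G$ is locally absolutely continuous, with
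$$G_{ab}'(T)=2\int_M\langle\nabla u_a,\nabla u_b\rangle(\cdot,-T)\,d\nu_T\qquad\text{for almost every }T.$$
Thus the kernels of the matrices $G(T)$ decrease with $T$. Their intersection is trivial, because the heat kernel is positive and the $u_a$ are independent. So $G(T)$ is positive definite for large $T$.

For such $T$, the family $U_T=G(T)^{-1/2}U(\cdot,-T)$ is orthonormal in $L^2(\nu_T)$. For almost every such $T$,
$$N\,\En(U_T)=T\tr\big(G^{-1}G'\big)=T\,\frac d{dT}\log\det G(T).$$
On the other hand $\log\det G(T)\leq Nd\log T+C''$ for $T\geq1$. Consequently, for every $d'>d$ there is a $T$ with $\En(U_T)<d'$.

If $d\geq1$ is an integer, we take $d'=d+n^{-1/2}$ and apply Proposition \ref{tech} (ii). In general we take $d'=l+1-\frac12(l+1-d)$ and apply Proposition \ref{tech} (i). In both cases (\ref{mult}) concludes the proof. $\Box$

\subsection{Examples and a further application}

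We recall that the quaternionic projective space $\mathbb HP^p$, normalized by $\Ric_g=g$, has first eigenvalue $2-\frac2{p+2}$, with multiplicity $p(2p+3)$ (see \cite[Chapter 8]{Be}).

\begin{exmp}\label{ex1}
Let $M=\mathbb HP^p$, with $n=4p$ and $\Ric_g=(n-1)g$, and let $\delta=\frac1{p+2}$. Then
$$\lambda_{p(2p+3)}(M)=2(1-\delta)(n-1)<(1-\delta)\,\lambda_{n+2}(\sphere^n).$$
So the constant of Theorem \ref{MT1} (ii) satisfies $C(\delta)>p(2p+3)/(4p+2)>p/2$. In particular it cannot be taken equal to $1$, and it grows at least like $1/\delta$ as $\delta\to0$.
\end{exmp}

\begin{exmp}\label{ex2}
Let $l\geq1$, $a\geq l^2$ and $\delta=\frac1{p+2}$. Let $M$ be the product of $a$ copies of $\mathbb HP^p$ and a round sphere of dimension $4ap$, all normalized by $\Ric_g=g$. Then $n=8ap$ and $K=1$. Multiply a first eigenfunction of one of the projective factors by a spherical harmonic of degree $l-1$. The product has eigenvalue
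$$2-2\delta+(l-1)+\frac{(l-1)^2}{4ap-1}\leq l+1-\delta.$$
By (\ref{mult}),
$$\NN(l+1-\delta)\geq ap\,(2p+3)\,\frac{(4ap)^{l-1}}{(l-1)!}\geq\frac1{2^{l+2}(l-1)!}\cdot\frac{n^l}\delta.$$
Thus only the logarithmic factor in (\ref{quant}) may be superfluous.
\end{exmp}

\begin{cor}
Let $M^n$ be a closed, connected, minimally immersed submanifold of $\sphere^N$, contained in no great hypersphere. If $\Ric_g\geq cn\,g$ with $c>\frac1{l+1}$ for an integer $l\geq1$, then $N\leq C(l,c)\,n^l$. The threshold $\frac1{l+1}$ cannot be lowered.
\end{cor}

\textbf{Proof.} The $N+1$ coordinates are independent eigenfunctions with eigenvalue $n$. Apply (\ref{quant}) with $K=cn$. For the last assertion, consider the standard minimal immersion of $\sphere^n$ by the spherical harmonics of degree $l+1$. It has $N+1=m_{l+1}\geq n^{l+1}/(l+1)!$, and its induced metric satisfies $\Ric_g=\frac{n-1}{(l+1)(n+l)}\,n\,g$. $\Box$

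\section*{Appendix A. Estimates for the functions $\theta$ and $\Phi_c$}

We use the notation (\ref{steps}).

\begin{lemmaA}\label{A1}
Let $c>0$ and $\alpha>\beta>0$.
\begin{itemize}
\item[(i)] $\displaystyle\theta\Big(\frac\alpha c\Big)-\theta\Big(\frac\beta c\Big)\leq\min\Big\{B(\alpha,\beta),\ \frac{2c}\alpha\cdot\frac{\alpha-\beta}\beta\Big\}$.
\item[(ii)] If $\alpha\geq c$, then $\Phi_c(\alpha)\geq\alpha\,(1-\omega(\alpha/c))$. For $x,y\geq1$ we have $\omega(x)\leq2/\sqrt x$ and $\omega(xy)\leq\omega(x)\,\omega(y)$.
\item[(iii)] $-\partial_c\Phi_c(\alpha)\geq\theta(\alpha/c)$.
\end{itemize}
\end{lemmaA}

\textbf{Proof.} We have $\theta(x)=\tanh(\frac12\log x)$ for $x\geq1$, and $B(\alpha,\beta)=\tanh(\frac12\log\frac\alpha\beta)$. The first bound in (i) holds because $\tanh$ is increasing and subadditive on $[0,\infty)$. The second follows from $\theta'(x)\leq2/x^2$.

For $x=\alpha/c\geq1$ we have $\Phi_c(\alpha)=c\,(x-1-2\log\frac{x+1}2)$, which gives the first assertion of (ii). The maximum of $\sqrt x\,\omega(x)$ is $4e^{-3/4}<2$. Submultiplicativity follows from $1+u+v\leq(1+u)(1+v)$ for $u,v\geq0$.

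Finally $-\partial_c\Phi_c(\alpha)=\int_1^xy\,\theta'(y)\,dy\geq\theta(x)$ for $x\geq1$, and both sides of (iii) vanish for $x\leq1$. $\Box$

\begin{lemmaA}\label{A2}
Let $q\geq3$ and $\theta_j(\alpha)=\theta(\alpha/q^j)$. For $\alpha>\beta>0$,
$$\sum_{j=0}^l\big(\theta_j(\alpha)-\theta_j(\beta)\big)\leq\Big(1+\frac4q\Big)B(\alpha,\beta)+\frac{\alpha-\beta}\beta\cdot\frac4\alpha\sum_{j=1}^lq^{j-1}\theta_j(\alpha).$$
Moreover $\frac4\alpha\sum_{j=1}^lq^{j-1}\theta_j(\alpha)\leq\frac6q$.
\end{lemmaA}

\textbf{Proof.} The last bound is a geometric sum over the indices $j$ with $q^j<\alpha$.

Write $J_j=\theta_j(\alpha)-\theta_j(\beta)$ and $B=B(\alpha,\beta)$. If $l=0$ or $\alpha\leq q$, only $J_0$ can be nonzero, and $J_0\leq B$. Otherwise let $k\geq1$ be the largest index $k\leq l$ with $q^k<\alpha$. Put $c=q^k$ and $p=\theta_k(\alpha)$.

For $i\leq k-2$ we have $\theta_{i+1}(\alpha)\geq\theta(q)\geq\frac12$. Lemma \ref{A1} (i) then gives
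$$J_i\leq\frac{\alpha-\beta}\beta\cdot\frac{4q^i}\alpha\,\theta_{i+1}(\alpha)\quad(i\leq k-2),\qquad p\,J_{k-1}\leq\frac{\alpha-\beta}\beta\cdot\frac{2q^{k-1}}\alpha\,\theta_k(\alpha).$$
It remains to show that
$$J_k+(1-p)J_{k-1}\leq\Big(1+\frac4q\Big)B.$$

If $\beta\geq c$, Lemma \ref{A1} (i) gives $J_k\leq B$ and $J_{k-1}\leq\frac2q\cdot\frac{\alpha-\beta}\alpha\leq\frac4qB$.

If $\beta<c$, then $J_k=p=B(\alpha,c)$. Put $u=B(c,\beta)$ and split $J_{k-1}$ at the point $c$. The preceding case bounds the upper part by $\frac4qp$, and Lemma \ref{A1} (i) bounds the lower part by $u$. The addition formula for $\tanh$ gives
$$B=\frac{p+u}{1+pu}\geq p+(1-p)u\geq p.$$
Therefore $J_k+(1-p)J_{k-1}\leq p+(1-p)u+\frac4qp\leq(1+\frac4q)B$. $\Box$

\section*{Appendix B. An estimate for the heat trace of the sphere}

\begin{lemmaB}\label{B1}
For all $n\geq2$ and $j\geq0$ there is a $t>0$ such that
$$\sum_{i\geq0}m_i\,e^{-t(\Lambda_i-\Lambda_j)}\leq8(j+1)\,m_j.$$
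\end{lemmaB}

\textbf{Proof.} The ratios
$$r_i=\frac{m_{i+1}}{m_i}=\frac{2i+n+1}{2i+n-1}\cdot\frac{i+n-1}{i+1}$$
decrease with $i$ and satisfy $1+\frac{n-1}{i+1}\leq r_i\leq1+\frac n{i+1}$. Define $t$ by $e^{t(2j+n)}=r_j$, and let $a_i$ be the general term of the series. Then $a_{i+1}/a_i=r_i\,e^{-t(2i+n)}$. This is at least $1$ for $i\leq j$, and at most $r_i/r_j\leq1$ for $i\geq j$. So $a_i\leq a_j=m_j$ for all $i$.

Put $y=\frac{n-1}{j+1}$. For $i+1\geq4(j+1)$ we have $r_i\leq1+\frac y2$, while $r_j\geq1+y$. Hence
$$\frac{a_{i+1}}{a_i}\leq1-\frac y{2(1+y)}\leq1-\frac1{2(j+2)}.$$
The sum is therefore at most $\big(4(j+1)+2(j+2)\big)m_j\leq8(j+1)m_j$. $\Box$

\end{document}
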